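\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\bd}{\partial}
\newcommand{\sm}{\setminus}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}
\title[Contactomorphism groups of overtwisted 3-manifolds]
{Uniform simplicity of contactomorphism groups of overtwisted 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K33; Secondary 53D35, 57S05, 20E32.}

\begin{abstract}
We prove that the identity component of the contactomorphism group of every
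closed overtwisted $3$-manifold is uniformly simple, with a constant independent
of the manifold. On this group and on its universal cover, all
conjugation-invariant norms are bounded, and so is the contact Hofer norm.
The same holds for the standard contact structures on connected sums of
$S^1\times S^2$. As a corollary we decide the boundedness of the universal cover
for all contact structures compatible with positively twisted fibered Seifert
multilinks in homology $3$-spheres.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\xi)$ be a closed, connected, cooriented contact manifold,
$\Cont_0(M,\xi)$ the identity component of its contactomorphism group and $G$ the
universal cover of $\Cont_0(M,\xi)$. A group is called {\it bounded} if every
conjugation-invariant norm on it is bounded. It is called {\it uniformly simple}
if there is a number $N$ such that, for each $f\ne 1$, every element is a product
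of at most $N$ conjugates of $f^{\pm1}$. In~\cite{bip}, Burago, Ivanov and
Polterovich raised the problem of deciding which transformation groups are
bounded, and proved that the identity component of the diffeomorphism group of a
closed $3$-manifold always is, cf.~\cite{tsuboi}.

The group $\Cont_0(M,\xi)$ is simple by a theorem of Rybicki~\cite{rybicki}, but
boundedness depends on the contact structure. Givental's nonlinear Maslov
index~\cite{givental} shows that $G$ is unbounded for the standard $\R P^3$, and
further unbounded norms were found in~\cite{cs, fpr}. In the opposite direction,
Fraser, Polterovich and Rosen~\cite{fpr} proved boundedness for the standard
spheres of dimension at least three. Courte and Massot~\cite{cm} proved the uniform
simplicity of $\Cont_0(M,\xi)$ and the boundedness of $G$ whenever $\xi$ is
compatible with an open book with flexible pages. No overtwisted contact
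structure has such an open book~\cite[Remark~1.2]{hs}. The $h$-principle for
overtwisted structures does not apply directly either, since an arbitrary contact
isotopy fixes no overtwisted disk. To our knowledge, boundedness has not been
decided for any closed overtwisted manifold.

We solve this problem in dimension three.

\begin{thm}\label{thm01}
Let $(M,\xi)$ be a closed, connected, cooriented contact $3$-manifold which is
either overtwisted or the standard $\#_n(S^1\times S^2)$ with $n\geq 0$. Then every
element of $G$ is
\begin{itemize}
\item[(1)] a product of at most $10$ commutators,
\item[(2)] a product of at most $80$ elements each supported in a Darboux ball, and
\item[(3)] a product of at most $640$ conjugates of $f^{\pm1}$, for any $f\in G$
whose image in $\Cont_0(M,\xi)$ is not the identity.
\end{itemize}
\end{thm}

We have not tried to optimize the constants. The next statement is an immediate
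consequence.

\begin{cor}\label{cor02}
For $(M,\xi)$ as in Theorem~\ref{thm01}, the group $\Cont_0(M,\xi)$ is uniformly
simple. Both $\Cont_0(M,\xi)$ and $G$ are bounded and have no non-zero homogeneous
quasimorphism. In particular, the discriminant norm of~\cite{cs} is bounded.
\end{cor}

Shelukhin's contact Hofer norm~\cite{shelukhin} is not conjugation-invariant, but
our method covers it as well.

\begin{thm}\label{thm03}
For $(M,\xi)$ as in Theorem~\ref{thm01} and any contact form for $\xi$, the contact
Hofer pseudo-norm is bounded on $G$, and hence on $\Cont_0(M,\xi)$.
\end{thm}

Hedicke and Shelukhin~\cite{hs} proved this for open books with subcritical pages,
which in dimension three means the standard $S^3$. For $S^1\times S^2$ they
obtained a bound along a Reeb flow and left the whole group open. They also showed
that a bound along one Reeb flow already excludes orderability in the sense
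of~\cite{ep}. Hedicke~\cite{hedicke} has recently established this weaker
property, non-orderability, for one overtwisted structure on $S^3$.

Combined with the results of Ishikawa~\cite{ishikawa}, Theorem~\ref{thm01} gives a
complete answer for the following class of contact structures. The terminology is
recalled in Section~6.

\begin{cor}\label{cor04}
Let $\xi$ be compatible with a fibered Seifert multilink in a homology $3$-sphere
$\Sigma=\Sigma(a_1,\ldots,a_k)$ with $a_1\cdots a_k>0$. Then $G$ is unbounded if
and only if the orientation of the multilink is canonical and $\Sigma$ is not $S^3$.
\end{cor}

Our starting point is the construction in~\cite{ishikawa}. There the contact form
near a link component is recorded by a plane curve, and at a negative component
this curve turns far enough to create a Lutz tube while compatibility is kept. We
place such a tube in an open book of an arbitrary overtwisted manifold and examine
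how it meets the skeleton of a page. One circle of the skeleton lies inside the
tube, and we read from the plane curve that it has a zigzag. The rest of the
skeleton misses an overtwisted disk of the tube, so it has zigzags once the circle
is ignored. We then show that a single zigzag allows all crossings of a moving
Legendrian curve with a fixed graph to be postponed to the end of the isotopy,
where they take place in a thin set. This replaces the $h$-principle for loose
Legendrians used in~\cite{cm}. The scheme of factoring an isotopy through
complements of skeleta is taken from~\cite{bip, tsuboi, cm}, and the Hofer estimate
on such a complement from~\cite{hs}.

Section~2 collects notation and known facts. The open books are constructed in
Section~3, and isotopies of curves with zigzags are factored in Section~4.
Theorems~\ref{thm01} and~\ref{thm03} are proved in Section~5. Section~6 contains
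the proof of Corollary~\ref{cor04} and a question.

\section{Preliminaries}

From now on $M$ has dimension three.

\subsection{Notation for contact isotopies}

An element $g\in G$ is a homotopy class of contact isotopies $g_t$, $t\in[0,1]$,
starting at the identity, and it acts on $M$ by $g_1$. For an open set
$O\subset M$, let $G(O)\subset G$ be the subgroup of classes of isotopies
compactly supported in $O$. We have $fG(O)f^{-1}=G(f(O))$, and $G(O)$ commutes
with $G(O')$ if $O\cap O'=\emptyset$.

Given a contact form $\alpha$, an isotopy is determined by its Hamiltonian
$H_t=\alpha(\dot g_t)\circ g_t^{-1}$. To {\it cut off} an isotopy is to multiply
$H_t$ by a cut-off function. The contact Hofer pseudo-norm $|g|$ is the infimum of
$\int_0^1\max|H_t|\,dt$ over the representatives of $g$. It satisfies
$|g^{-1}|=|g|$ and $|gh|\leq |g|+|h|$, see~\cite{shelukhin}.

We equip $\R^3$ with the form $dz-y\,dx$. A {\it Darboux ball} is an open subset
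of $M$ contactomorphic to an open box in $\R^3$ centered at the origin. Let $C$ be
a finite disjoint union of Darboux balls. By cutting off the dilations
$(x,y,z)\mapsto(tx,ty,t^2z)$, we can move any compact subset of $C$ into any
neighborhood of the centers by an element of $G(C)$. It can then be moved into any
non-empty open set by an element of $G$. In particular, every element of $G(C)$ is
supported in a single Darboux ball. We call a compact set $Q$ {\it cellular} if
every neighborhood of $Q$ contains such a union $C$ with $Q\subset C$.

\subsection{Legendrian curves and zigzags}

A {\it Legendrian curve in $O$} is a Legendrian submanifold which is closed as a
subset of $O$ and has finitely many components. A {\it Legendrian graph} is a
compact set $\Gamma\subset M$ with a finite set of vertices $P\subset\Gamma$ such
that $\Gamma\sm P$ is a Legendrian curve in $M\sm P$ whose components, the edges,
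are open arcs. A {\it perturbation} of $\Gamma$ is its image under a contact
isotopy with arbitrarily $C^\infty$-small Hamiltonian. Contact vector fields span
$TM$, so by Sard's theorem a perturbation makes the vertices and edges transverse
to any given smooth map. In particular it makes $\Gamma$ disjoint from finitely
many given curves. Disjointness from a compact set survives further perturbations.

A {\it path} is a smooth family $Z_t$ of Legendrian curves in $O$ which is
constant outside a compact subset of $O$. Homotopies of paths are compactly
supported and fix the endpoints. We use the Legendrian isotopy extension theorem
(see~\cite[Section~2.6]{geiges}) in two forms.
\begin{itemize}
\item[(E1)] Every path is induced by a contact isotopy supported in a prescribed
neighborhood of the compact set swept out by its moving part.
\item[(E2)] If representatives of $g,g'\in G(O)$, supported in $O$, induce
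homotopic paths starting at $Z$, then $g=g'uk$, where $k\in G(O\sm Z)$ and $u$ is
supported in a prescribed neighborhood of $Z$ in $O$.
\end{itemize}
For (E2), the theorem with a parameter represents $g'^{-1}g$ by an isotopy
preserving $Z$, and $u$ is obtained by cutting this isotopy off near $Z$.

Suppose that a Darboux ball meets a Legendrian curve in the $x$-axis. To insert a
{\it zigzag} is to replace a segment of the axis by an arc in the ball whose
front, the projection to the $xz$-plane, is an embedded Z-shaped or S-shaped arc
with two semicubical cusps. Up to compactly supported Legendrian isotopy, the
result depends only on the component and on the sign of the zigzag. Thus a zigzag
can be made arbitrarily small and slid along its component. In the Lagrangian
projection, inserting a zigzag amounts to adding a small kink.
See~\cite{ft, etnyre} for these facts.

\begin{dfn}
A Legendrian curve $Z$ in $O$ is {\it stabilized} if it is obtained from a
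Legendrian curve $\check Z$ by inserting one zigzag in each component, inside
disjoint Darboux balls with compact closures in $O$. We call these the
{\it zigzag balls}.
\end{dfn}

The following lemma is well known for knots.

\begin{lemma}\label{lemloose}
Let $\Gamma$ be a Legendrian graph with vertex set $P$. If $M\sm\Gamma$ contains an
overtwisted disk $D$, then $\Gamma\sm P$ is stabilized in $M\sm P$.
\end{lemma}

\begin{proof}
We use Eliashberg's $h$-principle~\cite{eliashberg} in the form
of~\cite[Theorems~1.1 and~1.2]{bem}. Let $A\subset M$ be closed. A plane field
which is contact near $A$ is homotopic relative to $A$ to a contact structure. If
$M\sm A$ is connected, two contact structures which agree near $A$, are
overtwisted on $M\sm A$ and are homotopic relative to $A$ as plane fields are
isotopic relative to $A$.

Let $(B,\xi_0)$ be a box in $\R^3$ and $Z_0\subset B$ the $x$-axis with a zigzag.
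For each edge, the Legendrian neighborhood theorem gives a contact embedding of a
thin tube around $Z_0$ which takes $Z_0$ to a subarc of that edge. Since $Z_0$ is
unknotted, $B$ shrinks smoothly into this tube relative to a thinner one. We
obtain smooth embeddings $j_i:B\to M\sm(D\cup P)$ with disjoint images which are
contact near $Z_0=j_i^{-1}(\Gamma)$. As $B$ deformation retracts to $Z_0$, the
plane fields $(j_i)_*\xi_0$ and $\xi$ on $j_i(B)$ are homotopic relative to a
neighborhood of $j_i(Z_0)$.

Let $B'\subset B$ be a slightly smaller closed box. Cutting off these homotopies
and applying the existence statement, we get a contact structure $\xi'$ which
equals $(j_i)_*\xi_0$ near each $j_i(B')$ and is homotopic to $\xi$ relative to
$\Gamma\cup D$. An isotopy relative to $\Gamma$ takes $\xi'$ to $\xi$. It takes the
interiors of the $j_i(B')$ to zigzag balls.
\end{proof}

\subsection{Commutators}

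By Rybicki~\cite{rybicki}, the identity component of the group of compactly
supported contactomorphisms of a contact manifold is perfect, and so is its
universal cover (cf.~\cite{fpr, cm}). Hence every $G(O)$ is perfect. We write
$[a,b]=aba^{-1}b^{-1}$. The next lemma is from~\cite{bip, tsuboi}.

\begin{lemma}\label{lemcomm}
Let $V\subset O$ be open sets.
\begin{itemize}
\item[(1)] If $\sigma\in G(O)$ and the sets $\sigma^j(V)$, $j\geq 0$, are pairwise
disjoint, then every element of $G(V)$ is a product of two commutators in $G(O)$.
\item[(2)] If $f\in G$ and $f(O)\cap O=\emptyset$, then every commutator in $G(O)$
is a product of four conjugates of $f^{\pm1}$.
\end{itemize}
\end{lemma}

\begin{proof}
For (1), write $g=[a_1,b_1]\cdots[a_r,b_r]$ in $G(V)$, and set
$c_j=[a_{j+1},b_{j+1}]\cdots[a_r,b_r]$ and $x^{(j)}=\sigma^jx\sigma^{-j}$. Then
\[
 g=\Big[\prod_{j=0}^{r-1}c_j^{(j)},\ \sigma\Big]\,
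   \Big[\prod_{j=1}^r a_j^{(j)},\ \prod_{j=1}^r b_j^{(j)}\Big].
\]
For (2), the element $fa^{-1}f^{-1}$ commutes with $b$, so $[a,b]=[[a,f],b]$.
\end{proof}

\section{Open books with a Lutz tube}

A {\it Liouville surface} $(F,\beta)$ is a compact surface with a $1$-form such
that $d\beta$ is an area form and the vector field $Y$ defined by
$d\beta(Y,\cdot)=\beta$ points outward along $\bd F$. We denote the flow of $Y$ by
$Y^t$. The {\it skeleton} of $F$ is $\bigcap_{t>0}Y^{-t}(F)$.

\begin{prop}\label{propbook}
Let $(M,\xi)$ be as in Theorem~\ref{thm01}. There exist Legendrian graphs
$\Lambda_0\subset\Lambda$ and a cellular set $Q_0\subset\Lambda_0$ such that:
\begin{itemize}
\item[(1)] $\Lambda_0\sm Q_0$ is a stabilized Legendrian curve in $M\sm Q_0$.
\item[(2)] $\Lambda\sm\Lambda_0$ is a stabilized Legendrian curve in $M\sm\Lambda_0$.
\item[(3)] $M$ contains $F\times[-\eta,\eta]$ with $\xi=\ker(\beta+dz)$, where
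$(F,\beta)$ is a Liouville surface, and $\Lambda$ is the skeleton of $F\times\{0\}$.
\item[(4)] Every compact subset of $M\sm\Lambda$ is moved into
$U=\Int F\times(-\eta,\eta)$ by some element of $G$.
\end{itemize}
The curves in {\rm (1)} and {\rm (2)} may be empty.
\end{prop}

\begin{rem}
The zigzag balls in (1) are allowed to meet $\Lambda\sm\Lambda_0$. This is why we
can use an overtwisted disk to find them, although $M\sm\Lambda$ is tight by~(4).
\end{rem}

\subsection{Construction of the contact form}

Let $(F_0,\beta)$ be a connected Liouville surface for which $Y$ is gradient-like
for a Morse function, with only sources and saddles as zeros. Let $\phi$ be a
diffeomorphism of $F_0$, equal to the identity near $\bd F_0$, with
$\phi^*\beta-\beta$ exact. Every abstract open book has a representative of this
kind, see~\cite[Section~7.3]{geiges}. Take $n$ copies of the annulus
\[
   A=[-2,\ell]\times\R/\Z,\qquad \beta=s\,d\psi,
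\]
and join the point $(s,\psi)=(\ell,0)$ of each copy to one fixed component of
$\bd F_0$ by a Weinstein $1$-handle. Call the result $(F,\beta)$, and let $\hat F$
be its completion by cylindrical ends.

Fix $\ve\in\{0,1\}$ and a non-decreasing function $\rho$, with $\rho'$ even, such
that $\rho=-\ve$ for $s\leq-1$ and $\rho=0$ for $s\geq 1$. Extend $\phi$ to
$\hat F$ by $(s,\psi)\mapsto(s,\psi+\rho(s))$ on the annuli and by the identity
elsewhere. Then $\phi^*\beta-\beta=dT$ for a function $T$ which is constant on
each end. On the annuli, $T'(s)=s\rho'(s)$ and $T$ equals a constant $c$ for
$|s|\geq1$. Adding a constant to $T$, we arrange that
\begin{equation}\label{eqT}
   T>2\quad\text{and}\quad T>dT(Y).
\end{equation}
These conditions do not involve $\ell$, so we may then choose $\ell>2c$.

The form $\beta+dz$ descends to the mapping torus
\[
   \hat F\times\R\,/\,(x,z+T(x))\sim(\phi(x),z).
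\]
Over each end it reads $T\,d\mu+s\,d\lambda$, where $\mu=z/T$ and $\lambda$ are
angular coordinates and $|s|\to\infty$. After division by $|s|$ it extends over a
circle $\{r=0\}$, where $r^2=1/|s|$. The resulting closed contact manifold is the
one compatible with the open book $(F,\phi)$; this is the construction of Thurston
and Winkelnkemper~\cite{tw} with infinite ends.

Let $\Lambda$ be the skeleton of $F\times\{0\}$. It consists of the zeros of $Y$
and the stable separatrices of the saddles. In each annulus it is the union of the
circle $K=\{s=0\}$ and the arc $a=\{s\geq0,\ \psi=0\}$. We let $\Lambda_0$ be
$\Lambda$ with the open arcs $K\sm a$ removed. Both are Legendrian graphs.

Each annulus, with its end $s\to-\infty$ and the circle added there, gives a solid
torus $N=\{s\leq\ell\}$. Define coordinates $\mu,\lambda\in\R/\Z$ on $N$ by
\[
   \psi=\lambda-(\ve+\rho(s))\mu,\qquad z=T(s)\mu.
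\]
The $\mu$-circles are meridians, and
\begin{equation}\label{eqtube}
   \beta+dz=m(s)\,d\mu+s\,d\lambda,\qquad m=T-s(\ve+\rho).
\end{equation}
As in~\cite[Section~3.1]{ishikawa}, we read the contact structure from the plane
curve $(m(s),s)$. It turns monotonically around the origin, since $m-sm'=T>0$. We
have $m=c$ for $s\leq-1$, $m>1$ for $s\leq1$, and $m=c-\ve s$ for $s\geq1$. In
these coordinates
\[
   K=\{s=0,\ \mu=0\},\qquad \Lambda_0\cap N=a=\{s\geq0,\ \mu=\lambda=0\}.
\]

\subsection{Zigzags on the skeleton}

\begin{lemma}\label{lemdisk}
If $\ve=1$ and $n\geq 1$, then the complement of $\Lambda_0$ is overtwisted.
\end{lemma}

\begin{proof}
We have $m(c)=0$, so $N$ is a Lutz tube. The meridian disk
$\{s\leq c,\ \lambda=1/2\}$ is tangent to the contact structure along its
boundary, and it misses $a$.
\end{proof}

\begin{lemma}\label{lemkink}
For $\ve\in\{0,1\}$, the curve $\Lambda\sm\Lambda_0$ is stabilized in the
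complement of $\Lambda_0$.
\end{lemma}

\begin{proof}
The solid tori are disjoint, so we consider one of them. The slope $s/m$ increases
from $-\infty$ and reaches the value $2$ at $s_2=2c/(1+2\ve)<\ell$. On $\{s<s_2\}$
put
\[
   w=-\lambda,\qquad \theta=\mu+2\lambda,\qquad R=\frac{1}{2-s/m}.
\]
The form~\eqref{eqtube} is a positive multiple of $dw+R\,d\theta$. Regard
$R=\pi r^2$ and $\theta\in\R/\Z$ as polar coordinates on the plane. This identifies
$\{s<s_2\}$ with $\R^2\times\R/\Z$, and a Legendrian curve is recovered from its
projection to $\R^2$ by $w=-\int R\,d\theta$. The circle $K$ projects to the circle
$R=1/2$ traversed twice. The arc $a$ is the ray $\{R\geq1/2,\ \theta=0\}$ at height
$w=0$. Let $v$ be its endpoint.

We deform the projection of $K$ in two steps, keeping the branch through $v$ fixed
near $v$ and keeping $\oint R\,d\theta=1$. The lifts are then closed and unchanged
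near $v$.

First write the projection as a polar graph $R(\theta)$, $\theta\in[0,2]$. Deform
the constant function $1/2$ linearly to a positive function with
$R(2-\theta)=R(\theta)$ and $R'(1/2)<0$ such that $R\geq1/2$ on $[0,1/2]$ and
$R<1/2$ on $(1/2,1]$. Along each lift $w$ is strictly monotone and makes one full
turn. Hence the lifts are embedded and meet $a$ only in $v$. The final projection
has exactly one double point, at $\theta=1/2$. It consists of an outer loop and an
inner loop, and it meets the ray only in its endpoint.

Next shrink the inner loop to a small kink, and compensate for the lost area by
enlarging the outer loop away from the ray. The heights of the two branches at the
double point differ by the area of the inner loop, which stays in $(0,1)$. So the
lifts are again embedded and meet $a$ only in $v$. The last one has a zigzag away
from $a$, and the assertion follows from (E1).
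\end{proof}

\begin{proof}[Proof of Proposition~\ref{propbook}]
Suppose that $\xi$ is overtwisted, and take $n=1$ and $\ve=1$. Then $(F,\phi)$ is
the boundary connected sum of $(F_0,\phi)$ and a Hopf band. By~\cite{torisu}, its
contact structure is $\xi'\#\xi_H$, where $\xi'$ is compatible with $(F_0,\phi)$ and
$\xi_H$ is a fixed structure on $S^3$. Connected sum with $\xi_H$ permutes the
homotopy classes of plane fields on $M$, and each class contains a contact
structure. So we can choose $\xi'$ on $M$ with $\xi'\#\xi_H$ homotopic to $\xi$.
By Giroux's theorem~\cite{giroux}, $\xi'$ is compatible with some $(F_0,\phi)$.
Our model is overtwisted by Lemma~\ref{lemdisk}, and hence contactomorphic to
$(M,\xi)$ by~\cite{eliashberg}. Let $Q_0$ be the vertex set of $\Lambda_0$.
Property~(1) follows from Lemmas~\ref{lemdisk} and~\ref{lemloose}.

For $\#_n(S^1\times S^2)$, take $\ve=0$, and let $F_0$ be a disk with radial $Y$
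and $\phi=\mathrm{id}$. Then $\Lambda_0$ is a union of $n$ smooth Legendrian arcs
issuing from the center. By sliding each arc along itself, we move $\Lambda_0$ into
a small Darboux ball around the center with a contact isotopy supported in any
given neighborhood of $\Lambda_0$. Thus $\Lambda_0$ is cellular, and (1) holds with
$Q_0=\Lambda_0$.

In both cases (2) is Lemma~\ref{lemkink}, and (3) holds for small $\eta$.

To prove (4), let $Q\subset M\sm\Lambda$ be compact and let $S$ be the closure of
the page $\hat F\times\{0\}$. Extend $S$ slightly beyond its boundary, and take a
Hamiltonian which is a defining function of the extended surface near $S$. Its
contact vector field is tangent to $S$ and directs the characteristic foliation.
With the right sign, it points inward along $\bd S$ and is a negative multiple of
$Y$ in the interior. Its flow therefore moves $S$ into any neighborhood of
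$\Lambda$, and so off $Q$. Applying the inverse flow to $Q$, we may assume that
\[
   Q\subset M\sm S=\{(x,z)\,;\,x\in\hat F,\ 0<z<T(x)\}.
\]
Now consider the maps
\begin{equation}\label{eqkappa}
   \kappa_t(x,z)=(Y^{-t}(x),e^{-t}z),\qquad
   \kappa_t^*(\beta+dz)=e^{-t}(\beta+dz).
\end{equation}
By~\eqref{eqT}, the function $z/T$ decreases along this flow, so $\kappa_t$ maps
$M\sm S$ into itself for $t\geq0$. For large $t$ we have $\kappa_t(Q)\subset U$,
and it remains to cut off the flow.
\end{proof}

\section{Isotopies of stabilized curves}

In this section $(M,\xi)$ is any closed contact $3$-manifold.

\begin{prop}\label{propfact}
Let $O\subset M$ be open, $Q_0\subset O$ cellular and $Z$ a stabilized Legendrian
curve in $O\sm Q_0$; either of $Q_0$ and $Z$ may be empty. Suppose that $Z\cup Q_0$
lies in a Legendrian graph $\Lambda$. Then there exists $d\in G$ such that every
$g\in G(O)$ can be written as
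\[
   g=b\,h\,k\,h',\qquad b\in G(M\sm\Gamma),\quad h,h'\in G(M\sm L),\quad
   k\in G(O\sm(Z\cup Q_0)),
\]
where $\Gamma$ is a perturbation of $\Lambda$ and $L$ is a perturbation of
$d(\Lambda)$.
\end{prop}

\begin{rem}
The curve $g_t(Z)$ may cross $L$ arbitrarily often. If we view $L$ locally as a
fiber of the front projection, a crossing is the passage of a front over a point.
A zigzag lets us reroute the point through the tip of a cusp. A cusp can be drawn
out into an arbitrarily thin spike, so the crossing can then be carried out near an
arc, and an arc misses $\Gamma$ by general position.
\end{rem}

\subsection{Crossing through a cusp}

Fix a Legendrian graph $L$ and an open set $O'$.

\begin{dfn}
A path of Legendrian curves in $O'$ is {\it free} if all its curves miss $L$. It is
{\it thin} if there is a compact arc $J\subset O'$ such that, for every
neighborhood $W\subset O'$ of $J$, the path is homotopic to a free path followed by
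a path induced by a contact isotopy supported in $W$.
\end{dfn}

Free paths are thin. Note that the free path in the definition may depend on $W$,
but $J$ may not.

\begin{lemma}\label{lemcross}
Let $Z_t$, $|t|\leq t_0$, be a path in $O'$ which meets $L$ only for $t=0$, at a
single point $p$ on an edge. Suppose that the velocity of the path and the tangent
lines of $Z_0$ and $L$ span $T_pM$, and that $Z_0$ is stabilized with zigzag balls
whose closures miss $L$. Then the path is homotopic to a concatenation of thin
paths.
\end{lemma}

\begin{proof}
We may change the path by homotopies and add or remove free paths at its ends.

{\it Step 1: moving a zigzag close to $p$.}
Choose Darboux coordinates centered at $p$, on a small neighborhood away from the
zigzag balls, in which $L$ is the $y$-axis. Since $Z_0$ is not tangent to $L$, it
is locally of the form $\{y=u'(x),\ z=u(x)\}$. Replacing $(y,z)$ by
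$(y-u'(x),z-u(x))$, we make it the $x$-axis. Let $\check Z$ be $Z_0$ with the
zigzag on the component through $p$ removed. It meets $L$ only in $p$.

Cut off the contact vector fields $\bd_x$ and $\bd_z$ inside the chart. For
$w=(w_1,w_2)$, let $T_w$ be the composition of their flows for times $w_1$ and
$w_2$. Choose a box $B$ around the origin and a much smaller disk $D$ centered at
the origin of the $xz$-plane such that, for $w\in D$, the map $T_w$ is the
translation by $(w_1,0,w_2)$ on $B$ and $T_w(\check Z\sm B)$ misses $L$.

By shrinking and sliding the zigzag in $O'\sm L$, we find $e\in G(O'\sm L)$ such
that $e(Z_0)$ is $\check Z$ with a zigzag in $B$ whose front lies in $\Int D$. Up
to homotopy, $e(Z_t)$ differs from $Z_t$ by free paths at the ends, so we replace
$Z_t$ by $e(Z_t)$. Let $\Phi$ be the front of $Z_0\cap B$. For $w\in D$,
\[
   T_w(Z_0)\cap L\neq\emptyset\quad\text{if and only if}\quad -w\in\Phi .
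\]
The embedded arc $\Phi$ cuts $D$ into two components. Because of its Z or S shape,
{\it each component contains the narrow wedge of one of the two cusps}.

{\it Step 2: rerouting the crossing.}
Near $p$, the curve $Z_t$ is the $1$-jet graph of a function $u_t$, and
$\bd_tu_t(0)\ne0$ at $t=0$ by assumption. For small $(t,\tau)$, the curve
$T_{(0,\tau)}(Z_t)$ meets $L$ exactly when $u_t(0)+\tau=0$. This equation defines
a curve transverse to both axes of the $t\tau$-plane. Hence we may replace our
path by a path $T_{w(t)}(Z_0)$, where $-w(t)$ runs from one component $D_-$ of
$D\sm\Phi$ to the other component $D_+$. Since $D$ is simply connected and $D_\pm$
are connected, all such routes agree up to homotopy and free paths. We choose a
short segment which leaves $D_-$ through the tip of the cusp whose wedge lies in
$D_-$, along the tangent line of that cusp.

{\it Step 3: the new path is thin.}
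Let $Z^*$ be the curve of the new path which meets $L$, and let $(0,y_0,0)$ be the
intersection point. Pass to the coordinates $(x,y-y_0,z-y_0x)$, and change the
signs of the first two if necessary. This preserves $L$ and the contact form. Near
the origin, $Z^*$ is now parametrized as $(X(y),y,V(y))$ with
\[
   X(0)=V(0)=0,\qquad V'(y)=yX'(y)>0\quad\text{for }y\ne0.
\]
Its wedge opens towards positive $x$. The path is $S_\tau(Z^*)$ with $\tau$ running
from $-\delta$ to $\delta$, where $S_\tau$ is a contact isotopy which translates by
$(\tau,0,0)$ near the origin. We can take $\delta>0$ as small as we like.

Let $\mathcal F$ be the convex set of smooth functions $f:\R\to[0,2\delta]$
supported in $[-\delta,\delta]$ with $zf'(z)\leq0$. For $f\in\mathcal F$, let
$Z^*_f$ be obtained from $Z^*$ by replacing the above arc with
\begin{equation}\label{eqspike}
   y\longmapsto\Big(X(y)-f(V(y)),\ \frac{y}{1-yf'(V(y))},\ V(y)\Big).
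\end{equation}
The denominator is at least $1$, since $y$ and $V(y)$ have the same sign. The
derivative of the first coordinate is $X'\,(1-yf'(V))$, so the arc is Legendrian.
It is embedded, because $V$ is injective, $V'\ne0$ for $y\neq0$, and the second
coordinate has derivative $1$ at $y=0$. For small $\delta$ the modified part stays
close to the origin. Therefore $Z^*_f$ is embedded, and for $|\tau|\leq\delta$,
\[
   S_\tau(Z^*_f)\cap L\ne\emptyset\quad\text{if and only if}\quad \tau=f(0).
\]

Take $f_\nu\in\mathcal F$ supported in $[-\nu,\nu]$ with $f_\nu(0)=2\delta$. In the
convex parameter space $[-\delta,\delta]\times\mathcal F$, our path from
$(-\delta,0)$ to $(\delta,0)$ is homotopic to the broken line
\[
   (-\delta,0)\longrightarrow(\delta,f_\nu)\longrightarrow(\delta,0).
\]
Along the first segment $\tau-f(0)=-\delta$, so this part is free. Along the
second, only the points with $|V(y)|\leq\nu$ move. By~\eqref{eqspike}, for small
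$\nu$ they stay in any given neighborhood of the arc
$J=[-\delta,\delta]\times\{0\}\times\{0\}$. By (E1), the path is thin.
\end{proof}

\subsection{Proof of Proposition~\ref{propfact}}

We first choose $d$. Let $\check Z$ be $Z$ with its zigzags removed, and let $L_0$
be a perturbation of $\Lambda$ disjoint from $\Lambda\cup\check Z$. Shrink the
zigzags by an element $e\in G(O\sm Q_0)$. If they are small enough, the closure of
$e(Z)$ misses $L_0$, and there is a finite disjoint union of Darboux balls, with
closure in $O\sm L_0$, which contains $Q_0$ and the closures of the new zigzag
balls. Apply $e^{-1}$ to all of these. We obtain a graph
$L=e^{-1}(L_0)=d(\Lambda)$ missing the closure of $Z$, and a finite disjoint union
$C$ of Darboux balls with closure in $O\sm L$. The set $C$ contains the compact
set $Q$ formed by $Q_0$ and the closures of zigzag balls of $Z$. These properties
survive perturbations of $L$.

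Now let $g\in G(O)$. We reduce to an isotopy which fixes $Q$. Perturb $L$ so that
it misses the trajectories under $g_t$ of the centers of $C$. Cutting off $g_t$
near these trajectories gives $h_0\in G(O\sm L)$ such that $h_0^{-1}g$ is
supported away from a neighborhood of the centers. Let $e'\in G(C)$ move $Q$ into
this neighborhood. Then
\[
   g=h_1\,g'\,h',\qquad h_1=h_0e',\quad g'=e'^{-1}h_0^{-1}g\,e',\quad h'=e'^{-1},
\]
with $h_1,h'\in G(O\sm L)$ and $g'\in G(O\sm Q)$.

Put $O'=O\sm Q_0$ and consider the path $Z_t=g'_t(Z)$ in $O'$. All its curves are
stabilized, with the same zigzag balls. Perturb $L$ once more, so little that it
still misses the supports of $h_1$ and $h'$. We can arrange that $Z_1$ misses $L$,
and that the map $(q,t)\mapsto g'_t(q)$ on $Z\times[0,1]$ misses the vertices of
$L$ and is transverse to its edges. This map is stationary outside a compact set,
so there are finitely many intersections. A further perturbation near the
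intersection points makes their times distinct.

By Lemma~\ref{lemcross}, the path $Z_t$ is homotopic to a concatenation of thin
paths. Let $J_1,\ldots,J_r$ be their arcs, in chronological order. For any
neighborhood $W_j\subset O'$ of $J_j$, the $j$-th path is induced up to homotopy by
a product $b_jv_j$ with $b_j\in G(W_j)$ and $v_j\in G(O'\sm L)$. The pair
$(b_j,v_j)$ depends on $W_j$, but not on the other neighborhoods. By (E2),
\[
   g'=b_rv_r\cdots b_1v_1\,u\,k,\qquad u\in G(O'\sm L),\quad k\in G(O'\sm Z).
\]
Setting $w_j=h_1v_r\cdots v_{j+1}$, we obtain $g=bhkh'$ with
\[
   b=(w_rb_rw_r^{-1})\cdots(w_1b_1w_1^{-1}),\qquad
   h=h_1v_r\cdots v_1u\in G(M\sm L).
\]

It remains to choose the $W_j$, which we do in the order $j=r,\ldots,1$, starting
with $\Gamma=\Lambda$. When $W_r,\ldots,W_{j+1}$ have been chosen, $w_j$ is
determined. Perturb $\Gamma$ so that it misses the arc $w_j(J_j)$ and still misses
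the compact supports of the $w_ib_iw_i^{-1}$ with $i>j$. Then choose $W_j$ so small
that $w_j(W_j)$ misses $\Gamma$. After $r$ steps we have $b\in G(M\sm\Gamma)$, and
the total perturbation is as small as we wish.
\qed

\section{Proofs of Theorems~\ref{thm01} and~\ref{thm03}}

Let $Q_0\subset\Lambda_0\subset\Lambda$ and $U$ be as in
Proposition~\ref{propbook}. Apply Proposition~\ref{propfact} first with $O=M$ and
$Z=\Lambda_0\sm Q_0$. Then apply it to the resulting factor in $G(M\sm\Lambda_0)$,
with $O=M\sm\Lambda_0$, $Z=\Lambda\sm\Lambda_0$ and the empty cellular set. This
writes every $g\in G$ as
\begin{equation}\label{eqseven}
   g=b_1h_1\,(b_2h_2\,k\,h_2')\,h_1'.
\end{equation}
Here $k\in G(M\sm\Lambda)$, $b_i\in G(M\sm\Gamma_i)$ and
$h_i,h_i'\in G(M\sm L_i)$. The graphs $\Gamma_i$ and $L_i$ are perturbations of
$\Lambda$ and $d_i(\Lambda)$, and $d_1,d_2\in G$ do not depend on $g$.

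\subsection{Conjugation-invariant norms}

\begin{lemma}\label{lemhandle}
Every element of $G(M\sm\Lambda)$ is a product of two commutators, and also a
product of $16$ elements supported in Darboux balls.
\end{lemma}

\begin{proof}
By Proposition~\ref{propbook}~(4), it suffices to treat elements of $G(U)$. The
flow~\eqref{eqkappa} maps $U$ into itself for $t\geq0$. After cutting off, it moves
any compact subset of $U$ into any neighborhood of $\Lambda$. Let $F'=Y^{-1}(F)$.
Using this contraction and a translation in $z$, we conjugate the given element
into $G(V)$, where $V=\Int F'\times(\eta/4,\eta/2)$. Let $\sigma\in G(U)$ agree
with $\kappa_{\log2}$ on $F'\times[0,\eta/2]$. The sets $\sigma^j(V)$ are pairwise
disjoint, so by Lemma~\ref{lemcomm}~(1) the element is a product of two commutators
in $G(U)$.

Cover $\Lambda$ by two finite disjoint unions $C_1$ and $C_2$ of Darboux balls:
small balls around the vertices, and standard neighborhoods of compact subarcs of
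the edges. Finitely many contact vector fields, each supported in $C_1$ or $C_2$,
span $TM$ along $\Lambda$. By Sard's theorem there are $s_i\in G(C_i)$ such that
$s=s_1s_2$ displaces $\Lambda$, and hence a neighborhood $W$ of $\Lambda$. Each
commutator in $G(U)$ is conjugate to one in $G(W)$. By Lemma~\ref{lemcomm}~(2) it
is a product of four conjugates of $s^{\pm1}$, and so of eight elements supported
in Darboux balls.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm01}]
Apply the identity $bhkh'=b\,(hh')\,(h'^{-1}kh')$ twice to~\eqref{eqseven}. It
shows that $g$ is a product of five conjugates of elements of $G(M\sm\Lambda)$.
Assertions (1) and (2) now follow from Lemma~\ref{lemhandle}.

For (3), choose a Darboux ball $B$ with $f(B)\cap B=\emptyset$. A cut-off dilation
$\sigma\in G(B)$ and a small open set $V$ around a point of $B$ other than the
center satisfy the hypothesis of Lemma~\ref{lemcomm}~(1). Every element supported
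in a Darboux ball is conjugate into $G(V)$. By the two parts of
Lemma~\ref{lemcomm}, it is a product of eight conjugates of $f^{\pm1}$. Together
with (2), this gives the bound $640$.
\end{proof}

\subsection{The Hofer norm}

The next lemma is due to Hedicke and Shelukhin~\cite{hs}. We include a proof in
our setting.

\begin{lemma}\label{lemhofer}
The Hofer pseudo-norm is bounded on $G(M\sm\Lambda)$.
\end{lemma}

\begin{proof}
Let $E$ be an upper bound for the ratio of the given contact form to $\beta+dz$ on
$U$. The Hamiltonian of $\kappa_t$ with respect to $\beta+dz$ is $-z$. Cut it off
as $-z\chi_1(x)\chi_2(e^tz)$, where $\chi_1$ and $\chi_2$ take values in $[0,1]$
and are supported in $\Int F$ and $(-\eta,\eta)$. This function is bounded by
$\eta e^{-t}$. Thus, for every compact subset of $U$ and every $t\geq0$, some
element of norm at most $E\eta$ agrees with $\kappa_t$ near that subset.

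Fix a compact neighborhood $U_0\subset U$ of $\Lambda$, and fix $d\in G$ with
$d(M\sm\Int U_0)\subset U$. Let $g\in G(M\sm\Lambda)$. There is $e$ with
$|e|\leq E\eta$ such that $e(U_0)$ misses the support of $g$. Then
$g'=de^{-1}ged^{-1}$ lies in $G(U)$. Conjugation by $\kappa_t$ multiplies
Hamiltonians with respect to $\beta+dz$ by $e^{-t}$. So there is $e'$ with
$|e'|\leq E\eta$ and $|e'g'e'^{-1}|\leq1$. Hence $|g|\leq4E\eta+2|d|+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm03}]
Take the perturbations in~\eqref{eqseven} to have norm at most $1$. Each of the
seven factors is then conjugate into $G(M\sm\Lambda)$ by an element of norm at most
$1+\max(|d_1|,|d_2|)$. The theorem follows from Lemma~\ref{lemhofer} and the
triangle inequality.
\end{proof}

\section{Fibered Seifert multilinks}

Let $\Sigma=\Sigma(a_1,\ldots,a_k)$ be a Seifert fibered homology $3$-sphere, in
the notation of~\cite{ishikawa}. A {\it Seifert multilink} is a finite union of
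fibers with non-zero integer multiplicities. Its orientation is {\it canonical} if
its components are all oriented along the fibers or all against them. Suppose that
$a_1\cdots a_k>0$ and that the multilink is fibered. Ishikawa proved that the
compatible contact structure is Stein fillable if the orientation is canonical and
overtwisted otherwise~\cite[Theorem~1.1]{ishikawa}. In the canonical case, the
structure constructed in~\cite[Section~4]{ishikawa} is invariant under the circle
action and transverse to its orbits.

\begin{proof}[Proof of Corollary~\ref{cor04}]
If the orientation is not canonical, then $\xi$ is overtwisted. If it is canonical
and $\Sigma=S^3$, then $\xi$ is tight and hence standard. In both cases $G$ is
bounded by Corollary~\ref{cor02}.

In the remaining case, the circle action or its inverse is the Reeb flow of a
contact form for $\xi$. Recall that a closed contact manifold is {\it orderable}
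if it has no contractible loop of contactomorphisms with positive
Hamiltonian~\cite{ep}. If a closed orderable contact manifold has a periodic Reeb
flow, then $G$ carries an unbounded conjugation-invariant norm~\cite{fpr}. So it
suffices to check orderability.

If $\pi_1(\Sigma)$ is infinite, then every fiber has infinite order in it. The
Reeb flow then has no contractible closed orbit, and this implies
orderability~\cite{afm}. If $\pi_1(\Sigma)$ is finite, then $\Sigma$ is the
Poincar\'e sphere. It is covered by $\R P^3$, where the fibration becomes a circle
bundle over $S^2$ and $\xi$ becomes the standard structure. The latter is
orderable~\cite{givental, ep}. A contractible positive loop would lift to this
cover, so $\Sigma$ is orderable as well.
\end{proof}

The proof of Proposition~\ref{propbook} is $3$-dimensional, and we make no claim
about overtwisted manifolds of higher dimension. In dimension three,
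Corollary~\ref{cor04} suggests asking whether Theorem~\ref{thm01} covers all
bounded cases.

\begin{ques}
Is $G$ unbounded for every closed tight contact $3$-manifold other than
$\#_n(S^1\times S^2)$, $n\geq0$?
\end{ques}

\end{document}
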